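\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Smooth}{\textnormal{\textsc{Smooth}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\title{Deterministic Online Edge Coloring with $\Delta+\widetilde O(\sqrt{\Delta})$ Colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how many colors beyond the maximum degree $\Delta$ are needed to edge-color an $n$-node graph online. The best known deterministic algorithm uses $O(\Delta^{15/16}\log^{1/16}n)$ extra colors [BSVW FOCS'25]. Even with randomization, and even for bipartite graphs under one-sided node arrivals, the best known bound is $O(\Delta^{2/3}\log^{1/3}n)$ [BSVW SOSA'24].

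\smallskip
We give a \emph{deterministic} algorithm for \emph{general} graphs under adversarial \emph{edge} arrivals that uses $O(\sqrt{\Delta\log n}\cdot\log(2+\Delta/\log n))$ extra colors. We also show that deterministic algorithms need $\Omega(\sqrt{\Delta\log n})$ extra colors whenever $\log n\le\Delta\le n^{0.99}$, already under one-sided node arrivals. This determines the number of extra colors in both models up to one factor of $\log(2+\Delta/\log n)$. Finally, we give a deterministic \emph{polynomial-time} algorithm with $\widetilde O(\Delta^{3/4})$ extra colors, which answers a question of [BSVW SODA'25].
\end{abstract}

\section{Introduction}

The edges of an $n$-node graph of known maximum degree $\Delta$ arrive one by one. Each must receive its final color on arrival, and adjacent edges must get different colors. Offline, $\Delta+1$ colors suffice \cite{Viz64}. Online, the greedy algorithm uses $2\Delta-1$ colors, and Bar-Noy, Motwani and Naor \cite{BMN92} showed that no deterministic algorithm does better when $\Delta$ is at most a small multiple of $\log n$.

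For larger degrees, Blikstad, Svensson, Vintan and Wajc \cite{BSVW25a} showed that greedy can be beaten deterministically. Their algorithm uses $(\frac{e}{e-1}+o(1))\Delta$ colors for $\Delta=\omega(\log n)$, in bipartite graphs where the nodes of one side arrive together with all their edges. The same authors \cite{BSVW25b} later obtained $\Delta+O(\Delta^{15/16}\log^{1/16}n)$ colors in general graphs under edge arrivals. This settles the leading term, but leaves the second term far from the lower bound of $\Delta+\Omega(\sqrt\Delta)$ \cite{CPW19}. Whether that lower bound can be matched was asked in \cite{BSVW24a}, for randomized algorithms under one-sided arrivals.

We match it up to logarithmic factors, deterministically and under edge arrivals.

\begin{theorem}\label{thm:main}
There is a deterministic online algorithm that edge-colors simple $n$-node graphs of maximum degree $\Delta$ under edge arrivals, with $n$ and $\Delta$ known, using
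\[
\Delta+O\Big(\sqrt{\Delta\log n}\cdot\log\Big(2+\frac{\Delta}{\log n}\Big)\Big)\quad\text{colors.}
\]
\end{theorem}

Node arrivals are a special case of edge arrivals, so the theorem also applies to the model of \cite{BSVW25a}. The factor $\sqrt{\log n}$ is needed even there.

\begin{theorem}\label{thm:lower}
Let $n\ge2\Delta$. Every deterministic online algorithm uses at least
\[
\Delta+\Big\lfloor\min\Big\{\tfrac{\Delta}{2},\ \sqrt{\tfrac{\Delta}{2}\ln\big\lfloor\tfrac{n}{2\Delta}\big\rfloor}\Big\}\Big\rfloor
\]
colors on some $n$-node bipartite graph of maximum degree $\Delta$ under one-sided node arrivals.
\end{theorem}

Thus, for $1/\Delta\le\eps\le1/4$, a deterministic $(1+\eps)\Delta$-coloring is possible once $\Delta\ge C\eps^{-2}\log^2(1/\eps)\log n$ for a constant $C$, and it requires $\Delta=\Omega(\eps^{-2}\log\lfloor n/2\Delta\rfloor)$. The previous sufficient condition had $\eps^{-16}$. Our two bounds do not quite meet. For $\log n\le\Delta\le n^{0.99}$, their second terms differ by a factor $O(\log(2+\Delta/\log n))$, and we have not been able to decide whether $\Delta+O(\sqrt{\Delta\log n})$ colors suffice.

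The algorithm of Theorem~\ref{thm:main} derandomizes an efficient randomized algorithm, but is not itself efficient. Beating greedy deterministically in polynomial time was left open in \cite{BSVW25a}. A second derandomization of our algorithm achieves this, and still improves on the number of colors in \cite{BSVW25b}.

\begin{theorem}\label{thm:poly}
In the setting of Theorem~\ref{thm:main}, there is a deterministic online algorithm that spends $\mathrm{poly}(n)$ time per edge and uses $\Delta+O\big(\Delta^{3/4}\log^{1/4}n\cdot\log(2+\Delta/\log n)\big)$ colors.
\end{theorem}

\subsection{Overview of our approach}

This overview is informal. We use $K=\Delta+q$ colors. Our starting point is the reweighting of \cite{BSVW24b,BSVW25b}. Each node $w$ gives each color $c$ a weight $y_{wc}$, initially $1$. If a step removes $c$ from the palette of $w$ with probability $h$, then the weight drops to $0$ when this happens and is divided by $1-h$ otherwise. So the weights are martingales, whatever the adversary does. An edge $uv$ would like to take color $c$ with probability about $y_{uc}y_{vc}/K$.

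\paragraph{The obstacle.}
For an available color, write $y_{uc}=K/S_{uc}$ and call $S_{uc}$ its \emph{stock}. Under this rule, edge $uv$ lowers $S_{uc}$ by $y_{vc}$. If the stocks always stay above about $q$, then $\ip{y_u}{y_v}$ is concentrated around $K$ for $q\gg\sqrt{\Delta\log n}$, and every edge finds a color. But the vectors $y_v$ are noisy, and the adversary may pick neighbors whose noise drains the same colors. The algorithm of \cite{BSVW25b} gives up on such colors and pays for this with a backup palette. We instead keep \emph{every} stock on schedule by feedback.

\paragraph{Ledgers.}
Each node has a \emph{clock} $r_u$, the intended value of its stocks, and a \emph{ledger} recording how far each stock is from it. Before paying for $y_v$, node $u$ adjusts this vector in favor of its ledger. It scales every coordinate by $1\pm2\delta$, and makes a further correction of small $\ell_1$-norm. We prove a deterministic statement: if the neighbors' vectors satisfy a discrepancy condition, which we call \emph{tameness}, then the ledger stays small in every coordinate. The proof finds good adjustments offline by duality, and shows that the online rule tracks them.

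\paragraph{Tameness.}
As in \cite{BSVW25a}, we take a union bound over sets of nodes and sets of colors, rather than over futures. Our color sets may vary in time, and they pay for each change. The weights are martingales under any feedback rule, so the union bound need not know how the ledgers behave.

\paragraph{Reconciling the endpoints.}
The two endpoints adjust differently, but must agree on one color. Suppose $r_u\ge r_v$, and let $\gamma\approx\sqrt{\Delta\log n}$. We take $\delta=\gamma/r_v$, follow the scaling that $u$ prefers, and let $v$ absorb the disagreement. Each endpoint $w$ makes up the difference from its own preference by discarding a color with probability $O(\gamma/r_w)$. Summed over the life of $w$, this costs $O(\gamma\log(\Delta/\gamma))$ colors. This harmonic sum accounts for the extra logarithm in Theorem~\ref{thm:main}.

\subsection{Related work}

Against oblivious adversaries, $(1+o(1))\Delta$ colors for $\Delta=\omega(\log n)$ were first achieved under one-sided arrivals \cite{CPW19}, where the best bound was $\Delta+O(\Delta^{2/3}\log^{1/3}n)$ \cite{BSVW24a}. Under edge arrivals, the ratio $\frac{e}{e-1}+o(1)$ of \cite{KLSST22} was improved in \cite{BSVW24b} to $\Delta+O(\Delta^{3/4}\log^{1/2}\Delta+\Delta^{2/3}\log^{1/3}n)$ colors. Theorem~\ref{thm:main} improves both bounds for $\Delta=\omega(\log n)$. Randomized algorithms achieve $(1+o(1))\Delta$ colors already for $\Delta=\omega(\sqrt{\log n})$ \cite{BSVW25b}, and we do not improve on this below $\log n$. Dudeja, Goswami and Saks \cite{DGS25} obtained deterministic $(1+\eps)\Delta$-colorings for $\Delta=\Omega(n)$.

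The deterministic algorithms of \cite{BSVW25a,BSVW25b,DGS25} go through the reduction of \cite{BBKTW94}. We use pessimistic estimators \cite{Rag88}, as suggested in \cite{BSVW25a}. Blikstad, Maus and de Vos \cite{BMV26} apply these to the algorithm of \cite{BSVW25b} in distributed models, where nearby future edges are visible. Discarding colors to fix their survival probabilities resembles the equalizing coin flips of the nibble method \cite{MR02}. The hyperbolic cosine potential is standard in balancing games \cite{Spe77}, and exponential potentials are standard in online load balancing \cite{AAFPW97}. Our lower bound follows the plan of \cite{BMN92}, with averaging in place of a search for identical palettes.

\section{Preliminaries}

\textbf{Problem definition and notation.}
The node set and $\Delta<n$ are known in advance. Edges arrive one at a time, and form a simple graph of maximum degree at most $\Delta$. We write $L=\ln n$ and $x_+=\max\{x,0\}$. For $y\in\R^K$ and $A\subseteq[K]$, let $y(A)=\sum_{c\in A}y_c$. The all-ones vector is $\one$.

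\paragraph{Adversaries and tests.}
On each arriving edge, our randomized algorithm either \emph{aborts} or draws one of finitely many outcomes. Whether it aborts is determined by the edge and the past. A \emph{history} is a sequence of edges on which it did not abort, together with outcomes of positive probability. An \emph{adaptive adversary} chooses each edge knowing the history.

\begin{definition}
A \emph{test} is a nonnegative function $\Psi$ of the history with the following property. For every history, and every next edge on which the algorithm does not abort, the expected value of $\Psi$ after the step is at most its value before. The \emph{weight} of $\Psi$ is its initial value. It \emph{fires} at a history if $\Psi\ge1$ there.
\end{definition}

\begin{lemma}\label{lem:derand}
Consider a finite family of tests of total weight $\omega\le1/2$. Suppose that the algorithm never aborts right after a history at which none of them fires. Then it aborts with probability at most $\omega$ against any adaptive adversary. Moreover, outcomes can be chosen deterministically so that it never aborts. For this it suffices to evaluate the sum of the tests, for each outcome, to within $1/(4n^2)$.
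\end{lemma}
\begin{proof}
The sum of the tests is a nonnegative supermartingale, so it reaches $1$ with probability at most $\omega$. For the second claim, always choose the outcome with the smallest estimated sum. Some outcome does not increase the sum, so the chosen one increases it by at most $1/(2n^2)$. There are fewer than $n^2/2$ edges, so the sum stays below $3/4$.
\end{proof}

\paragraph{Martingales.}
We need a variant of Freedman's inequality \cite{Fre75} for processes that grow until they die. Its variance term is linear, rather than quadratic, in the upper bounds $M_i$.

\begin{lemma}\label{lem:grow}
Let $X_1,\dots,X_k$ be functions of the history, initially $1$, with $0\le X_i\le M_i$ always. Suppose that in each step $X_i$ \emph{dies} (becomes $0$) with probability $h_i\le1/2$, and otherwise becomes $X_i/(1-h_i)$. Here $h_i$ is determined by the history and the arriving edge, and $h_i=0$ if $X_i=0$. Suppose also that at most four of the $X_i$ die in any step. Then for all reals $\lambda$ and $f_i$ with $|f_i|\le1/(32M_i)$, there is a test of weight at most $e^{-\lambda}$ that fires whenever
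\[
\sum_i f_i(X_i-1)\ge32\sum_i f_i^2M_i+\lambda .
\]
\end{lemma}
\begin{proof}
Let $F_i(x)=f_ix+32f_i^2x(M_i-x)$ and
\[
\Psi=\exp\Big(\sum_iF_i(X_i)-\sum_i(f_i+32f_i^2M_i)-\lambda\Big).
\]
The claims on weight and firing hold because $F_i(1)\le f_i+32f_i^2M_i$ and $F_i(x)\ge f_ix$ on $[0,M_i]$.

Consider a step with current values $x_i$, and put $\hat x_i=x_i/(1-h_i)\le M_i$. The exponent changes by $\sum_i(F_i(\hat x_i)-F_i(x_i))-W$, where $W$ is the sum of $F_i(\hat x_i)$ over those $i$ that die. We have $|F_i(\hat x_i)|\le2|f_i|\hat x_i\le1/16$. Since at most four die, $|W|\le1/4$, and Cauchy--Schwarz gives $\E[W^2]\le16\sum_ih_if_i^2\hat x_i^2$. Also,
\[
(1-h_i)F_i(\hat x_i)-F_i(x_i)=-32f_i^2h_i(1-h_i)\hat x_i^2\le-16h_if_i^2\hat x_i^2 .
\]
From $e^{-W}\le1-W+W^2$ we get $\E[e^{-W}]\le\exp(-\E[W]+\E[W^2])$. Hence $\Psi$ is multiplied, in expectation, by at most $\exp\big(\sum_i[(1-h_i)F_i(\hat x_i)-F_i(x_i)]+\E[W^2]\big)\le1$.
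\end{proof}

\section{An Adaptive Algorithm}\label{sec:alg}

The algorithm has two parameters $B\ge L$ and $G\ge1$, which we set differently for Theorems~\ref{thm:main} and~\ref{thm:poly}. Choose integers $\gamma$ and then $q$, each within a factor of two of the smallest possible, such that
\begin{equation}\label{eq:params}
\gamma\ge\sqrt{128B\Delta},\qquad q\ge1000\gamma\ln\Big(3+\frac{2\Delta}{\gamma}\Big)+\frac{10^4\,G\Delta\ln(2\Delta)}{\gamma}.
\end{equation}
We use $K=\Delta+q$ colors. If $q>\Delta$, greedy already achieves this, so we assume $q\le\Delta$. Then
\[
1000\gamma\le q\le\Delta<n,\qquad K\le2\Delta,\qquad\gamma^2\ge64BK,\qquad\gamma\ge128L .
\]

Each node $w$ stores a \emph{palette} $P(w)\subseteq[K]$, a \emph{clock} $r_w$, a \emph{ledger} $Q_w\in\R^K$, and a \emph{stock} $S_{wc}$ for every $c\in[K]$. These determine
\[
y_{wc}=\begin{cases}K/S_{wc}&c\in P(w),\\0&\text{otherwise,}\end{cases}\qquad
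\rho_w=\lfloor r_w\rfloor,\qquad Y_w=\frac{2K}{\rho_w},\qquad\delta_w=\frac{\gamma}{\rho_w}.
\]
A node adjusts its neighbor's weights by the following rule.

\begin{definition}\label{def:smooth}
Let $Q\in\R^K$, $y\in\R_{\ge0}^K$, $0<\delta\le1/100$ and $b>0$. Then $\Smooth(Q,y,\delta,b)$ is the vector $z$ given by
\begin{equation}\label{eq:z}
z_c=(1-2\delta s_c)y_c-e^-_c+e^+_c,
\end{equation}
where $s_c=1$ if $Q_c>0$, and $s_c=-1$ otherwise. The corrections $e^-,e^+$ start at zero and are set greedily, with ties broken by index.
\begin{itemize}
\item Visit the colors with $Q_c>0$ in decreasing order of $Q_c$. Make each $e^-_c$ as large as possible subject to $e^-_c\le(1-2\delta)y_c$ and $\|e^-\|_1\le b$.
\item Visit the other colors in increasing order of $Q_c$. Make each $e^+_c$ as large as possible subject to $e^+_c\le1$ and $\|e^+\|_1\le b$.
\end{itemize}
\end{definition}

Note that $0\le z_c\le(1+2\delta)y_c+1$. The full procedure is Algorithm~\ref{alg:main}. The rounding in line~\ref{ln:load} serves only to keep the numbers short.

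\begin{algorithm}[htb]
\caption{Edge Coloring with Ledgers}\label{alg:main}
\begin{algorithmic}[1]
\State For every node $w$ and color $c$, set $P(w)\gets[K]$, $r_w\gets K$, $Q_{wc}\gets0$, $S_{wc}\gets K$.
\For{each arriving edge $uv$, named so that $r_u\ge r_v$}
\State \textbf{Abort} unless $K/2\le\ip{y_u}{y_v}\le3K/2$.\label{ln:check1}
\State $\delta\gets\delta_v$ and $\kappa\gets(1+2\delta)/(1-2\delta)$.
\State $z^u\gets\Smooth(Q_u,y_v,\delta,8BY_v/\delta)$ and $z^v\gets\Smooth(Q_v,y_u,\delta,8BY_u/\delta)$.\label{ln:smooth}
\State For all $c$: $\alpha^u_c\gets y_{uc}z^u_c/K$, \ $\alpha^v_c\gets y_{vc}z^v_c/K$, \ $\bar p_c\gets\min\{\alpha^u_c,\kappa\alpha^v_c\}$.
\State $\mu_u\gets1/\sum_c\bar p_c$, \ $\mu_v\gets\kappa\mu_u$, \ $p\gets\mu_u\bar p$.
\For{$w\in\{u,v\}$}
\State For all $c$: $\ell^w_c\gets\lceil K\mu_wz^w_c\rceil/K$ and $h^w_c\gets\ell^w_cy_{wc}/K$.\label{ln:load}
\State $r_w\gets r_w-\mu_w$, \ $Q_w\gets Q_w+\mu_w(z^w-\one)$, \ $S_w\gets S_w-\ell^w$.
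\State \textbf{Abort} unless $r_w\ge q/4$ and $\|Q_w\|_\infty\le q/20$.\label{ln:check2}
\EndFor
\State Draw a color from $p$, assign it to $uv$, and remove it from $P(u)$ and $P(v)$.
\For{$w\in\{u,v\}$, independently of all other draws}
\State Draw at most one color, each $c$ with probability $\beta^w_c=(h^w_c-p_c)/(1-p_c)$.
\State If a color was drawn, remove it from $P(w)$. \Comment{$w$ \emph{burns} the color.}
\EndFor
\EndFor
\end{algorithmic}
\end{algorithm}

The rest of this section proves the following theorem and deduces Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:adaptive}
Let $B=320L$ and $G=128\ln(2\Delta)$. There is a finite family of tests of total weight at most $n^{-2}$ such that Algorithm~\ref{alg:main} does not abort while none of them fires. In particular, the algorithm outputs a proper $(\Delta+q)$-edge-coloring with probability at least $1-n^{-2}$ against any adaptive adversary.
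\end{theorem}

Sections~\ref{sec:step}--\ref{sec:noabort} hold for all $B\ge L$ and $G\ge1$.

\subsection{Proof that Each Step Is Well Defined}\label{sec:step}

Without rounding we would have $S_{wc}=r_w-Q_{wc}$. Rounding lowers $S_{wc}$ by at most $\Delta/K\le1$ in total. So, by line~\ref{ln:check2}, after any history every node satisfies
\begin{equation}\label{eq:state}
\rho_w\ge100\gamma,\qquad\frac{r_w}{2}\le S_{wc}\le r_w+\frac q{20},\qquad0\le y_{wc}\le Y_w,\qquad Y_w\ge2,\qquad\delta_w\le\frac1{100}.
\end{equation}
Also, if $Y=2K/\rho$ and $Y'=2K/\rho'$ with $\rho,\rho'\ge100\gamma$, then $\gamma^2\ge64LK$ gives
\begin{equation}\label{eq:YY}
YY'\le\frac{K}{160000L}.
\end{equation}

\begin{lemma}\label{lem:step}
Suppose the edge $uv$ passes line~\ref{ln:check1}, and let $w\in\{u,v\}$. With $y,Y,\delta_w$ taken before the step:
\begin{enumerate}
\item[(a)] $1/2\le\mu_w\le3$, and $p$ is a probability distribution on $P(u)\cap P(v)$.
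\item[(b)] $p_c\le h^w_c\le6Y_uY_v/K\le1/100$ for all $c$, and $\sum_c\beta^w_c\le40\delta_w<1$.
\item[(c)] If the step does not abort, each $c\in P(w)$ is removed with probability exactly $h^w_c$. If it is not removed, $y_{wc}$ is divided by $1-h^w_c$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\pi_c=y_{uc}y_{vc}/K$, so that $\sum_c\pi_c\in[1/2,3/2]$. By \eqref{eq:z}, each of $\alpha^u,\alpha^v$ is a vector with coordinates $(1\pm2\delta)\pi_c$, plus an error of $\ell_1$-norm at most
\[
\frac{16BY_uY_v}{\delta K}=\frac{64BK}{\gamma\rho_u}\le\delta_u\le\delta_v=\delta .
\]
We have $\kappa(1-2\delta)=1+2\delta$, \ $\kappa(1+2\delta)-(1-2\delta)=8\delta/(1-2\delta)$, and $\kappa\le1.05$. Therefore
\begin{align}
\sum_c(\alpha^u_c-\bar p_c)&=\sum_c(\alpha^u_c-\kappa\alpha^v_c)_+\le(1+\kappa)\delta_u\le3\delta_u,\label{eq:lossu}\\
\sum_c(\kappa\alpha^v_c-\bar p_c)&=\sum_c(\kappa\alpha^v_c-\alpha^u_c)_+\le\frac32\cdot\frac{8\delta}{1-2\delta}+3\delta_u\le16\delta_v.\label{eq:lossv}
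\end{align}
Since $\sum_c\alpha^u_c\in[0.48,1.54]$, inequality \eqref{eq:lossu} gives $\sum_c\bar p_c\in[0.45,1.54]$. So $0.64\le\mu_u\le2.23$ and $\mu_u\le\mu_v\le3$. If $\bar p_c>0$, then both $y_{uc}$ and $y_{vc}$ are positive. This proves (a).

For (b), we have $h^w_c\ge\mu_w\alpha^w_c\ge p_c$. If $w'$ is the other endpoint, then $\ell^w_c\le3(1.02Y_{w'}+1)+1\le6Y_{w'}$. With \eqref{eq:YY}, this gives the upper bounds on $h^w_c$. Rounding adds at most $Y_w/K=2/\rho_w\le\delta_w$ to $\sum_ch^w_c$. So \eqref{eq:lossu} and \eqref{eq:lossv} give $\sum_c(h^w_c-p_c)\le16\mu_u\delta_w+\delta_w\le37\delta_w$. Dividing by $1-p_c\ge0.99$ proves (b).

For (c), color $c$ survives with probability $(1-p_c)(1-\beta^w_c)=1-h^w_c$. As $h^w_c=\ell^w_c/S_{wc}$ for $c\in P(w)$, its stock is multiplied by $1-h^w_c$.
\end{proof}

By (a), the coloring is proper. It remains to rule out aborts.

\subsection{Proof that Tame Inputs Keep the Ledgers Small}\label{sec:ledger}

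This subsection concerns a single ledger and involves no randomness. An \emph{input} is a triple $(y,Y,\delta)$ with $Y\ge2$, $y\in[0,Y]^K$ and $0<\delta\le1/100$. We write $\theta=\delta/Y$. A \emph{run} of a sequence of sets $A_1,\dots,A_m\subseteq[K]$ is a color $c$ together with a maximal nonempty interval of indices $t$ on which $c\in A_t$.

\begin{definition}\label{def:tame}
A sequence of inputs $(y_t,Y_t,\delta_t)_{t\le m}$ is \emph{tame} if, for each sign $\sigma\in\{\pm1\}$ and all sets $A_1,\dots,A_m\subseteq[K]$,
\begin{equation}\label{eq:tame}
\sum_{t=1}^m\Big(\sigma\theta_t\big(y_t(A_t)-|A_t|\big)-\theta_t\delta_t|A_t|-B\Big)_+\le G\cdot N,
\end{equation}
where $N$ is the number of runs of $A_1,\dots,A_m$.
\end{definition}

Fix a tame sequence of length $m\le K$, arbitrary numbers $\mu_t\in[0,3]$, and $R\ge\max_t1/\theta_t$. Put $b_t=B/\theta_t$ and $g=6GR$. Let $\mathcal Z_t$ be the polytope of all vectors of the form \eqref{eq:z}, with $y=y_t$ and $\delta=\delta_t$, where
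\[
s_c\in[-1,1],\qquad0\le e^-_c\le(1-2\delta_t)y_{tc},\qquad0\le e^+_c\le1,\qquad\|e^-\|_1,\|e^+\|_1\le2b_t .
\]
We first show that the ledger can be kept small in hindsight.

\begin{lemma}\label{lem:offline}
There are $z^*_t\in\mathcal Z_t$ such that $Q^*_t=\sum_{j\le t}\mu_j(z^*_j-\one)$ satisfies $\|Q^*_t\|_\infty\le g$ for all $t\le m$.
\end{lemma}
\begin{proof}
By the minimax theorem, it suffices to fix $\nu_1,\dots,\nu_m\in\R^K$ with $\sum_t\|\nu_t\|_1\le1$, and to find $z^*_t\in\mathcal Z_t$ with $\sum_t\ip{\nu_t}{Q^*_t}\le g$. Let $f_t=\sum_{j\ge t}\nu_j$ and $f_{m+1}=0$. Then
\[
\sum_t\ip{\nu_t}{Q^*_t}=\sum_t\mu_t\ip{f_t}{z^*_t-\one}.
\]
Take $z^*_t=\Smooth(f_t,y_t,\delta_t,2b_t)$. For $\tau>0$, let $A_t=\{c:f_{tc}>\tau\}$ and $A'_t=\{c:f_{tc}<-\tau\}$, so that
\[
\ip{f_t}{z^*_t-\one}=\int_0^\infty\Big[\big(z^*_t(A_t)-|A_t|\big)+\big(|A'_t|-z^*_t(A'_t)\big)\Big]\,d\tau .
\]
Drop the index $t$ for a moment. The sets $A$ and $A'$ are initial segments of the two orders in Definition~\ref{def:smooth}. Hence $z^*(A)=((1-2\delta)y(A)-2b)_+$ and $z^*(A')=(1+2\delta)y(A')+\min\{|A'|,2b\}$. With $D=y(A)-|A|$ and $D'=|A'|-y(A')$, we get
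\begin{align*}
z^*(A)-|A|&\le\big((1-2\delta)D-2\delta|A|-2b\big)_+\le2\big(D-\delta|A|-b\big)_+,\\
|A'|-z^*(A')&\le\big((1+2\delta)D'-2\delta|A'|-2b\big)_+\le2\big(D'-\delta|A'|-b\big)_+ .
\end{align*}
Each right-hand side is $2/\theta\le2R$ times a term of \eqref{eq:tame}. Let $N(\tau)$ be the total number of runs of the two sequences $(A_t)$ and $(A'_t)$. Tameness gives
\[
\sum_t\mu_t\ip{f_t}{z^*_t-\one}\le6RG\int_0^\infty N(\tau)\,d\tau .
\]
A run of color $c$ ends at $t$ only if $f_{tc}>\tau\ge f_{t+1,c}$ or $f_{tc}<-\tau\le f_{t+1,c}$. The set of such $\tau$ has measure at most $|f_{tc}-f_{t+1,c}|=|\nu_{tc}|$. So the integral is at most $1$.
\end{proof}

The online rule has four times the correction budget, which lets it track this solution.

\begin{lemma}\label{lem:online}
Let $Q_0=0$, \ $z_t=\Smooth(Q_{t-1},y_t,\delta_t,8b_t)$, and $Q_t=Q_{t-1}+\mu_t(z_t-\one)$. Then $\|Q_m\|_\infty\le120\,GR\ln K$.
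\end{lemma}
\begin{proof}
Take $z^*_t$ and $Q^*_t$ from Lemma~\ref{lem:offline}. Let $Z_t=Q_t-Q^*_t$, \ $\eta=6g$, and $\Phi_t=\sum_c\cosh(Z_{tc}/\eta)$, so that $\Phi_0=K$. Fix $t$. Let $s,e^\pm$ describe $z_t$, and let $s^*,e^{*\pm}$ describe $z^*_t$, as in \eqref{eq:z}. Then $Z_t-Z_{t-1}=\mu_t(x^1+x^2+x^3)$, where
\[
x^1_c=2\delta_t(s^*_c-s_c)y_{tc},\qquad x^2=e^{*-}-e^-,\qquad x^3=e^+-e^{*+}.
\]
Both $|x^1_c|+|x^2_c|+|x^3_c|$ and $|z_{tc}-1|$ are at most $2Y_t$, and $2\mu_tY_t\le6R\le g$. In particular,
\[
|Z_{tc}-Q_{t-1,c}|\le|Q_{tc}-Q_{t-1,c}|+|Q^*_{tc}|\le2g=\eta/3 .
\]
Put $\phi_c=\sinh(Z_{tc}/\eta)$ and $\psi_c=\sinh(Q_{t-1,c}/\eta)$. The inequality $|\sinh(a+d)-\sinh a|\le(e^{|d|}-1)\cosh a$ gives $|\phi_c-\psi_c|\le(|\psi_c|+1)/2$. Hence, for every $x\in\R^K$,
\[
\ip{\phi}{x}\le J(x)+\tfrac12\|x\|_1,\qquad\text{where}\quad J(x)=\sum_c\big(\psi_cx_c+\tfrac12|\psi_c||x_c|\big).
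\]

We claim that $J(x^i)\le0$ for $i=1,2,3$. For $x^1$, this holds because $\psi_cx^1_c\le0$ for every $c$.

For $x^2$, let $\tau=\min\{\psi_c:e^-_c>0\}$ if $\|e^-\|_1=8b_t$, and let $\tau=0$ otherwise. If $x^2_c<0$, then $e^-_c>0$, so $\psi_c\ge\tau\ge0$. Such a color contributes at most $-\frac12\tau|x^2_c|$ to $J(x^2)$. If $x^2_c>0$, then $e^-_c$ is below its cap $(1-2\delta_t)y_{tc}$, so $\psi_c\le\tau$ by the greedy order. Such a color contributes at most $\frac32\tau x^2_c$. The positive entries of $x^2$ sum to at most $2b_t$. If $\tau>0$, the negative entries sum to at most $-6b_t$. Thus $J(x^2)\le3\tau b_t-3\tau b_t=0$. The same argument applied to $-\psi$ and $-x^3=e^{*+}-e^+$ gives $J(x^3)\le0$.

By convexity of $\cosh$,
\[
\Phi_t-\Phi_{t-1}\le\frac1\eta\ip{\phi}{Z_t-Z_{t-1}}\le\frac{\mu_t}{2\eta}\sum_{i=1}^3\|x^i\|_1\le\frac{Kg}{2\eta}=\frac K{12}.
\]
So $\Phi_m\le K^2$, and $\|Q_m\|_\infty\le g+\eta\ln(2K^2)\le20g\ln K$.
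\end{proof}

\subsection{Proof that the Algorithm Does Not Abort on Tame Histories}\label{sec:noabort}

We need to refer to past weight vectors by names that are fixed in advance.

\begin{definition}
A \emph{label} is a triple $a=(w,d,\rho)$, with $w$ a node and $d,\rho$ integers satisfying $0\le d\le\Delta$ and $100\gamma\le\rho\le K$. Put $Y_a=2K/\rho$. The vector $y^a$ equals $y_w$ as long as $w$ has at most $d$ edges and $r_w\ge\rho$. Afterwards, it keeps its last such value.

A history is \emph{tame} if every sequence of at most $\Delta$ inputs $(y^{a_t},Y_{a_t},\gamma/\rho'_t)$ is tame. Here the $a_t$ are labels of distinct nodes, and the $\rho'_t$ are integers in $[100\gamma,K]$.
\end{definition}

There are at most $n^4$ labels, and $0\le y^a_c\le Y_a$ always, by \eqref{eq:state}. The \emph{current label} of $w$ is $a=(w,\deg w,\rho_w)$, where $\deg w$ counts the edges colored so far. It satisfies $y^a=y_w$ and $Y_a=Y_w$, and $y^a$ never changes afterwards.

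Clocks are updated before any random draw. So whether $y^a$ follows $y_w$ through a step is determined by the history and the edge. By Lemma~\ref{lem:step}, the coordinates $y^a_c$ therefore grow and die as in Lemma~\ref{lem:grow}. A step removes at most two colors from each of two nodes. Thus that lemma applies to any collection of coordinates of labels of distinct nodes.

Products of two such coordinates need one correction. Let $a,a'$ be labels of distinct nodes $w,w'$. A \emph{joint step} is the arrival of the edge $ww'$, provided that both labels follow this step. There is at most one, since the graph is simple. Define $X^{a,a'}_c=y^a_cy^{a'}_c$ before the joint step, and $X^{a,a'}_c=(1-p_c)y^a_cy^{a'}_c$ after it, where $p$ is the distribution used in that step.

\begin{lemma}\label{lem:basic}
There is a family of $O(n^8)$ \emph{basic tests}, of total weight at most $4n^{-4}+n^{-3}$, such that the following hold at any history where none of them fires.
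\begin{enumerate}
\item[(a)] $\big|\sum_cy^a_c-K\big|\le40\sqrt{LKY_a}\le K/10$ for every label $a$.
\item[(b)] $\big|\sum_cX^{a,a'}_c-K\big|\le40\sqrt{LKY_aY_{a'}}\le K/10$ for all labels $a,a'$ of distinct nodes.
\item[(c)] Every node has burned at most $q/2$ colors.
\end{enumerate}
\end{lemma}
\begin{proof}
In a joint step, a color in both palettes survives in both with probability
\[
(1-p_c)(1-\beta^w_c)(1-\beta^{w'}_c)=\frac{(1-h^w_c)(1-h^{w'}_c)}{1-p_c}\ge\frac12 .
\]
If it survives, $X^{a,a'}_c$ is divided by exactly this probability. Any other step affects at most one of the two factors. So Lemma~\ref{lem:grow} applies to $(X^{a,a'}_c)_c$ with $M=Y_aY_{a'}$, as it does to $(y^a_c)_c$ with $M=Y_a$. In both cases $LM\le K/160000$, by \eqref{eq:YY}.

Take $\lambda=12L$, and let all $f_c$ equal $f$ or all equal $-f$, where $f=\sqrt{12L/(32KM)}\le1/(32M)$. One of the two resulting tests fires if the sum deviates from $K$ by at least $24L/f$, and $24L/f\le40\sqrt{LKM}$. These at most $4n^8$ tests each have weight at most $n^{-12}$. This gives (a) and (b).

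For (c), let $U_w$ count the steps in which $w$ burned a color. Let $V_w$ be the sum of $\sum_c\beta^w_c$ over the steps of $w$ so far. Since $1+(e-1)x\le e^{2x}$ for $x\ge0$, the function $\exp(U_w-2V_w-4L)$ is a test of weight $n^{-4}$. Each step of $w$ lowers $r_w$ by at least $1/2$, so at most two of its steps start with any given value of $\rho_w$. By Lemma~\ref{lem:step}(b),
\[
V_w\le2\sum_{\rho=100\gamma}^K\frac{40\gamma}{\rho}\le80\gamma\ln\frac{2\Delta}{\gamma}.
\]
If the test does not fire, then $U_w\le160\gamma\ln(2\Delta/\gamma)+4L\le q/2$.
\end{proof}

\begin{lemma}\label{lem:noabort}
If a history is tame and no basic test fires at it, then Algorithm~\ref{alg:main} does not abort on the next edge.
\end{lemma}
\begin{proof}
Let $uv$ be the next edge. It has not arrived before, so the current labels of $u$ and $v$ have had no joint step. By Lemma~\ref{lem:basic}(b), the edge passes line~\ref{ln:check1}, and Lemma~\ref{lem:step} applies. Fix $w\in\{u,v\}$.

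Consider the clock first. By Lemma~\ref{lem:basic}(c), $|P(w)|\ge K-\Delta-q/2=q/2$. By Lemma~\ref{lem:basic}(a), $\sum_cy_{wc}\le3K/2$. So some $c\in P(w)$ has $y_{wc}\le3K/q$, that is, $S_{wc}\ge q/3$. By \eqref{eq:state}, $r_w\ge q/3-q/20$. The step lowers $r_w$ by at most $3$, so it stays at least $q/4$.

Next consider the ledger. List the inputs $(y_{w'},Y_{w'},\delta)$ that $w$ has used in line~\ref{ln:smooth}, including the present one. They come from distinct neighbors $w'$. Each vector equals $y^a$, where $a$ is the label of $w'$ that was current at the time. So this sequence is tame. Each input has $\delta\ge\delta_{w'}$, and hence $1/\theta\le Y_{w'}/\delta_{w'}=2K/\gamma$. By Lemma~\ref{lem:online} with $R=2K/\gamma$, the updated ledger satisfies
\[
\|Q_w\|_\infty\le\frac{240\,GK\ln K}{\gamma}\le\frac{480\,G\Delta\ln(2\Delta)}{\gamma}\le\frac q{20}.
\]
Thus line~\ref{ln:check2} is passed as well.
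\end{proof}

\subsection{From Tameness to Edge Coloring}

\begin{proof}[Proof of Theorem~\ref{thm:adaptive}]
We add tests that enforce tameness. There is one for each choice of the following data:
\begin{itemize}
\item a sign $\sigma$ and a length $k\in[\Delta]$;
\item labels $a_1,\dots,a_k$ of distinct nodes, and integers $\rho'_1,\dots,\rho'_k\in[100\gamma,K]$;
\item sets $A_1,\dots,A_k\subseteq[K]$ with $N\ge1$ runs.
\end{itemize}
Let $\delta_t=\gamma/\rho'_t$ and $\theta_t=\delta_t/Y_{a_t}$. Apply Lemma~\ref{lem:grow} to the coordinates $y^{a_t}_c$ with $c\in A_t$, using bounds $Y_{a_t}$, coefficients $\sigma\theta_t/32$, and $\lambda=10kL+4N\ln(2\Delta)$. Note that $32(\theta_t/32)^2Y_{a_t}=\theta_t\delta_t/32$. So if this test does not fire, then
\begin{equation}\label{eq:linear}
\sum_{t=1}^k\Big(\sigma\theta_t\big(y^{a_t}(A_t)-|A_t|\big)-\theta_t\delta_t|A_t|\Big)\le32\lambda=Bk+GN .
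\end{equation}

There are at most $n^6$ choices for each pair $(a_t,\rho'_t)$. A run is specified by a color and two indices, so at most $(2\Delta)^{3N}$ sequences of sets have $N$ runs. The new tests therefore have total weight at most
\[
2\sum_{k\ge1}n^{-4k}\sum_{N\ge1}(2\Delta)^{-N}\le n^{-4}.
\]

Suppose none of them fires. To verify \eqref{eq:tame}, keep only the indices $t$ whose terms are positive. If there are none, we are done. Otherwise the corresponding sets $A_t$ are nonempty, and deleting the other indices does not increase the number of runs. Applying \eqref{eq:linear} to this subsequence gives \eqref{eq:tame}. So the history is tame.

Together with the basic tests, the total weight is at most $5n^{-4}+n^{-3}\le n^{-2}$. Lemmas~\ref{lem:noabort} and~\ref{lem:derand} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:adaptive} and Lemma~\ref{lem:derand}, some deterministic algorithm uses at most $\Delta+q$ colors. Here $\gamma=\Theta(\sqrt{\Delta L})$, so \eqref{eq:params} gives
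\[
q=O\Big(\sqrt{\Delta L}\cdot\Big(\log\Big(2+\frac\Delta L\Big)+\frac{\ln^2(2\Delta)}{L}\Big)\Big).
\]
If $\Delta\le L^2$, then $\ln^2(2\Delta)=O(L)$. Otherwise $\ln(2\Delta)=O(\log(2+\Delta/L))$ and $\ln(2\Delta)=O(L)$. In both cases the second term in the parentheses is at most a constant times the first.
\end{proof}

\section{A Polynomial-Time Algorithm}

Only the tests for tameness are too numerous to evaluate. With larger $B$ and $G$, we can do without them, because the basic tests already control pairwise inner products. Assume $\Delta\ge L$, since otherwise greedy proves Theorem~\ref{thm:poly}.

\begin{lemma}\label{lem:pairwise}
Let $B\ge44\sqrt{\Delta L}$ and $G\ge3\lceil\sqrt{2\Delta/L}\,\rceil$. Then every history at which no basic test fires is tame.
\end{lemma}
\begin{proof}
Write $\xi^a=y^a-\one$. By Lemma~\ref{lem:basic}(a), $\|\xi^a\|_2^2\le1.1KY_a+K\le2KY_a$.

Let $a,a'$ be labels of distinct nodes. If they had a joint step, its distribution satisfied $p_c\le6Y_aY_{a'}/K\le1/100$, by Lemma~\ref{lem:step}(b). In any case, Lemma~\ref{lem:basic}(b) and \eqref{eq:YY} give
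\[
\ip{y^a}{y^{a'}}\le\Big(1+\frac{12Y_aY_{a'}}{K}\Big)\sum_cX^{a,a'}_c\le K+41\sqrt{LKY_aY_{a'}} .
\]
Using Lemma~\ref{lem:basic}(a) again,
\[
\ip{\xi^a}{\xi^{a'}}=\ip{y^a}{y^{a'}}-\sum_cy^a_c-\sum_cy^{a'}_c+K\le121\sqrt{LKY_aY_{a'}} .
\]

Now fix a sequence of inputs $(y_t,Y_t,\delta_t)$ coming from labels of distinct nodes, and let $\xi_t=y_t-\one$. Fix a sign $\sigma$ and sets $A_t$ with $N$ runs. Put $k=\lceil\sqrt{K/L}\,\rceil$. Split the indices whose terms in \eqref{eq:tame} are positive, in order, into batches of $k$, leaving a remainder of fewer than $k$.

For a batch $I$, let $A_I=\bigcap_{t\in I}A_t$ and $W=\sum_{t\in I}\theta_t^2Y_t=\sum_{t\in I}\theta_t\delta_t$. By the bounds above and Cauchy--Schwarz,
\[
\Big\|\sum_{t\in I}\theta_t\xi_t\Big\|_2^2\le2KW+121\sqrt{LK}\Big(\sum_{t\in I}\theta_t\sqrt{Y_t}\Big)^2\le123k\sqrt{LK}\cdot W .
\]
Since $\sqrt{xx'}\le x+x'/4$, it follows that
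\[
\sigma\sum_{t\in I}\theta_t\xi_t(A_I)\le\sqrt{|A_I|W\cdot123k\sqrt{LK}}\le|A_I|W+31k\sqrt{LK}\le\sum_{t\in I}\big(\theta_t\delta_t|A_t|+B\big).
\]
As $\theta_t|\xi_{tc}|\le1$, the batch therefore contributes to \eqref{eq:tame} at most $k$ for each color that lies in some but not all of the sets $A_t$, $t\in I$. Such a color has a run that starts or ends between the first and last indices of $I$. So all batches together contribute at most $2kN$. Finally, $|A_t|\le N$ for every $t$, so the remainder contributes at most $kN$. The total is at most $3kN\le GN$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Choose integers $B=\Theta(\sqrt{\Delta L})$ and $G=\Theta(\sqrt{\Delta/L})$ that satisfy Lemma~\ref{lem:pairwise}. Note that $B\ge L$. By Lemmas~\ref{lem:noabort} and~\ref{lem:pairwise}, we may apply Lemma~\ref{lem:derand} with the basic tests alone. Now $\gamma=\Theta(\Delta^{3/4}L^{1/4})$. The second term of $q$ in \eqref{eq:params} is $O(\Delta^{3/4}L^{-3/4}\ln(2\Delta))=O(\gamma)$, so the number of colors is as claimed.

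It remains to bound the running time. The stocks are multiples of $1/K$ in $(0,K]$. The quantities $z,\alpha,\mu,p,h,\beta$ of a step depend on the clocks and ledgers only through comparisons and the integers $\rho_w$. They are therefore rationals of polynomial length, with no growth from step to step. Each clock or ledger entry is a sum of polynomially many such rationals.

A step has at most $K(K+1)^2$ outcomes, and there are $O(n^8)$ basic tests. Each test is the exponential of an explicit expression of polynomial size and polynomially bounded value, built from these rationals, $L$, and square roots. So their sum can be evaluated to within $1/(4n^2)$ in polynomial time.
\end{proof}

\section{A Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $k=\lfloor n/(2\Delta)\rfloor$ and $s=\lfloor\min\{\Delta/2,\sqrt{(\Delta/2)\ln k}\}\rfloor$. The claim is trivial if $s=0$. Otherwise, suppose that a deterministic algorithm always uses at most $K=\Delta+s-1$ colors. Renaming colors in order of first use, we may assume that they lie in $[K]$.

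Present $k$ disjoint complete bipartite graphs, each with $\Delta$ offline nodes and $\Delta-1$ online nodes. Every offline node $u$ is left with a set $F(u)$ of exactly $s$ unused colors. Choose a uniformly random set $C$ of $s$ colors. Then
\[
\Pr[C\cap F(u)=\emptyset]=\prod_{i=0}^{s-1}\Big(1-\frac{s}{K-i}\Big)\ge\Big(1-\frac s\Delta\Big)^s\ge e^{-2s^2/\Delta}\ge\frac1k .
\]
There are $k\Delta$ offline nodes, so for some $C$ at least $\Delta$ of them have $C\cap F(u)=\emptyset$. Present one last online node, adjacent to $\Delta$ such nodes. Its $\Delta$ edges need distinct colors from $[K]\setminus C$, which has only $\Delta-1$ elements. This is a contradiction. The graph has maximum degree $\Delta$ and $k(2\Delta-1)+1\le n$ nodes, and we pad it with isolated nodes.
\end{proof}

\begin{thebibliography}{BBKTW94}

\bibitem[AAFPW97]{AAFPW97}
J.~Aspnes, Y.~Azar, A.~Fiat, S.~Plotkin, and O.~Waarts.
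On-line routing of virtual circuits with applications to load balancing and machine scheduling.
\emph{Journal of the ACM}, 44(3), 1997.

\bibitem[BBKTW94]{BBKTW94}
S.~Ben-David, A.~Borodin, R.~Karp, G.~Tardos, and A.~Wigderson.
On the power of randomization in on-line algorithms.
\emph{Algorithmica}, 11(1), 1994.

\bibitem[BMN92]{BMN92}
A.~Bar-Noy, R.~Motwani, and J.~Naor.
The greedy algorithm is optimal for on-line edge coloring.
\emph{Information Processing Letters}, 44(5), 1992.

\bibitem[BMV26]{BMV26}
J.~Blikstad \textcircled{r} Y.~Maus \textcircled{r} T.~de~Vos.
Deterministic edge coloring with few colors in CONGEST.
arXiv:2603.02689, 2026.

\bibitem[BSVW24a]{BSVW24a}
J.~Blikstad, O.~Svensson, R.~Vintan, and D.~Wajc.
Simple and asymptotically optimal online bipartite edge coloring.
In \emph{SOSA}, 2024. arXiv:2311.04574.

\bibitem[BSVW24b]{BSVW24b}
J.~Blikstad, O.~Svensson, R.~Vintan, and D.~Wajc.
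Online edge coloring is (nearly) as easy as offline.
In \emph{STOC}, 2024. arXiv:2402.18339.

\bibitem[BSVW25a]{BSVW25a}
J.~Blikstad, O.~Svensson, R.~Vintan, and D.~Wajc.
Deterministic online bipartite edge coloring.
In \emph{SODA}, 2025. arXiv:2408.03661.

\bibitem[BSVW25b]{BSVW25b}
J.~Blikstad, O.~Svensson, R.~Vintan, and D.~Wajc.
Online edge coloring: Sharp thresholds.
In \emph{FOCS}, 2025. arXiv:2507.21560.

\bibitem[CPW19]{CPW19}
I.~R. Cohen, B.~Peng, and D.~Wajc.
Tight bounds for online edge coloring.
In \emph{FOCS}, 2019. arXiv:1904.09222.

\bibitem[DGS25]{DGS25}
A.~Dudeja, R.~Goswami, and M.~Saks.
Randomized greedy online edge coloring succeeds for dense and randomly-ordered graphs.
In \emph{SODA}, 2025. arXiv:2406.13000.

\bibitem[Fre75]{Fre75}
D.~A. Freedman.
On tail probabilities for martingales.
\emph{Annals of Probability}, 3(1), 1975.

\bibitem[KLSST22]{KLSST22}
J.~Kulkarni, Y.~P. Liu, A.~Sah, M.~Sawhney, and J.~Tarnawski.
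Online edge coloring via tree recurrences and correlation decay.
In \emph{STOC}, 2022.

\bibitem[MR02]{MR02}
M.~Molloy and B.~Reed.
\emph{Graph Colouring and the Probabilistic Method}.
Springer, 2002.

\bibitem[Rag88]{Rag88}
P.~Raghavan.
Probabilistic construction of deterministic algorithms: Approximating packing integer programs.
\emph{Journal of Computer and System Sciences}, 37(2), 1988.

\bibitem[Spe77]{Spe77}
J.~Spencer.
Balancing games.
\emph{Journal of Combinatorial Theory, Series B}, 23(1), 1977.

\bibitem[Viz64]{Viz64}
V.~G. Vizing.
On an estimate of the chromatic class of a $p$-graph.
\emph{Diskret.\ Analiz}, 3, 1964.

\end{thebibliography}

\end{document}
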